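\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Partial regularity for fractal conservation laws]{Smoothing and partial regularity\\ for fractal conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that entropy solutions of fractal conservation laws of any order $\lambda\in(0,1)$ are regular outside a small closed set. In every dimension $d$, and for every locally Lipschitz flux, bounded data become locally BV at the rate of the fractional heat equation. For $C^2$ fluxes, the solution is locally Lipschitz outside a closed set whose time slices all have dimension at most $d-\lambda$, and it is $C^\infty$ in space there when the flux is smooth. A smooth source term is allowed. An example with such a source shows that, for $C^2$ fluxes, the dimension $d-\lambda$ cannot be lowered.
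\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the regularity of solutions of the fractal conservation law
\begin{equation}\label{eq}
\left\{
\begin{array}{ll}
\partial_{t}u+\dv f(u)=g[u]+h(x)&(x,t)\in Q_T:=\R^d\times(0,T),\\
u(x,0)=u_{0}(x)&x\in\R^d,
\end{array}
\right.
\end{equation}
where $u_0$ is bounded, $f$ is locally Lipschitz, $h$ is a smooth source, and $g=-(-\Delta)^{\lambda/2}$ with $\lambda\in(0,1)$. The case of main interest is $h=0$. The operator $g$ has symbol $-|\xi|^\lambda$, and it admits the representation (cf.~\cite{DI,Landkof})
\begin{equation*}
g[v](x)=c_{\lambda}\int_{\R^d}\frac{v(x+z)-v(x)}{|z|^{d+\lambda}}\,dz,\qquad c_\lambda>0.
\end{equation*}

Equations of this kind describe nonlinear transport in competition with anomalous diffusion. The standard model is the fractional Burgers' equation
\begin{equation}\label{burgers}
\partial_tu+u\partial_xu=g[u],
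\end{equation}
whose physical background is discussed in \cite{Alibaud,BFW}.

The behavior of solutions depends on the order of the diffusion. They are smooth when $\lambda>1$ \cite{DGV} and, for Burgers' equation, when $\lambda=1$ \cite{CC,KNS}. When $\lambda<1$, shocks can form and persist \cite{ADV,KNS}, weak solutions are not unique \cite{AA}, and the problem is well-posed in Alibaud's class of entropy solutions \cite{Alibaud}. For this reason \eqref{eq} is usually described as having no smoothing effect.

Little is known about entropy solutions while singularities are present. The energy inequality gives $\lambda/2$ derivatives in $L^2$, and Ole\u{\i}nik's inequality gives a BV bound for \eqref{burgers} \cite{AA}. Solutions of \eqref{burgers} become regular after a long enough time. This was shown by Chan, Czubak and Silvestre \cite{CCS} for $\lambda$ close to $1$, and by Kiselev \cite{Kiselev} for all $\lambda$ in the periodic case. Silvestre \cite{Sil1} proved differentiability under an a priori H\"older condition on the drift. For pure conservation laws, the known regularizing effects rest on a nondegeneracy condition on the flux (cf.~\cite{LPT,Sil2}). A partial regularity theorem in the spirit of Caffarelli, Kohn and Nirenberg \cite{CKN} was obtained by Colombo and Haffter \cite{CH} for the related quasi-geostrophic equation, with $\lambda$ close to $1$. We know of no such theorem for \eqref{eq}, even in the case \eqref{burgers}.

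The question also matters in numerical analysis. Cifani, Jakobsen and Karlsen \cite{CJK} introduced a discontinuous Galerkin (DG) method for \eqref{eq}. Their nonlinear error estimate assumes BV data, while the high-order estimates of \cite{CJK,LG} assume a globally smooth solution. The computations in \cite{CJK} display shocks which appear and vanish, and one would like to know what the solution looks like between them.

In this paper we show that \eqref{eq} has a strong smoothing effect for all $\lambda\in(0,1)$ and all $d\geq1$, with no convexity or nondegeneracy of the flux. First, the solution is locally BV at every positive time (Theorem \ref{thm:smoothing}). For integrable data and $h=0$ we obtain
$$|u(\cdot,t)|_{BV(\R^d)}\leq Ct^{-1/\lambda}\|u_0\|_{L^1(\R^d)}$$
with a constant which does not depend on $f$. Second, and this is our main result, for smooth $f$ the solution is classical and $C^\infty$ in space outside a closed set $\Sigma$. At \emph{every} positive time, the slice of $\Sigma$ has locally finite $(d-\lambda)$-dimensional Hausdorff measure (Theorem \ref{thm:partial}). For $f\in C^2$ the same holds with Lipschitz regularity outside $\Sigma$. As a consequence, in one dimension, DG spaces on adapted meshes approximate every entropy solution to an order higher than one (Corollary \ref{cor:approx}).

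The proofs use one device. The jumps of $g$ longer than $\ell$ act as a damping of strength $\ell^{-\lambda}$ together with a smooth source, and $\ell$ can be chosen anew at each point where an estimate is needed. Splitting $g$ by the length of the jumps is classical: it underlies the entropy formulation \cite{Alibaud,DI} and the coupling of L\'evy processes \cite{SW}. We first apply it to the integral of the local oscillation of $u$, which is the averaged modulus of Sendov and Popov \cite{SP}, using sup-convolutions as in the theory of viscosity solutions \cite{CIL}. We then apply it in a two-point maximum principle (cf.~\cite{IL,KNV}), where we borrow from Kiselev \cite{Kiselev} the idea of a modulus of continuity whose jump at the origin closes in finite time. The two estimates are joined along the trajectories of a mollified velocity field, as done for incompressible flows in \cite{CV,CH,Vasseur}.

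Finally, we construct stationary solutions whose singular sets have dimension arbitrarily close to $d-\lambda$ (Theorem \ref{thm:sharp}). These examples have a $C^2$ flux and a nonzero smooth source. We do not know whether $d-\lambda$ can be lowered when $h=0$ or when $f$ is smooth; plane shocks show that it cannot be lowered below $d-1$.

\section{Entropy solutions and a splitting of the nonlocal operator}
Let $B_\rho(x)$ denote the open ball in $\R^d$, let $B_\rho:=B_\rho(0)$, and set
$$\osc_\rho v(x):=\esssup_{B_\rho(x)}v-\essinf_{B_\rho(x)}v.$$
Oscillations, convolutions and the derivatives $D^k$ refer to the space variable. We fix an even function $0\leq\omega\in C_c^\infty(B_1)$ with integral one, and write $\omega_r(x):=r^{-d}\omega(x/r)$. Throughout the paper we assume that
\begin{itemize}
\item[\emph{A1}:] $u_0\in L^\infty(\R^d)$,
\item[\emph{A2}:] $f:\R\to\R^d$ is locally Lipschitz continuous,
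\item[\emph{A3}:] $h\in C_b^\infty(\R^d)$, i.e., $h$ and all its derivatives are bounded.
\end{itemize}
Let $g^{\leq r}$ and $g^{>r}$ be the parts of the integral $g$ over $|z|\leq r$ and $|z|>r$.

\begin{definition}\label{def:entropy}
An entropy solution of \eqref{eq} is a function $u\in L^\infty(Q_T)\cap C([0,T];L^1_{\mathrm{loc}}(\R^d))$ such that $u(\cdot,0)=u_0$ and
\begin{multline*}
\int_{Q_T}|u-k|\big(\varphi_t+g^{\leq r}[\varphi]\big)\\
+\sgn(u-k)\Big((f(u)-f(k))\cdot\nabla\varphi+(g^{>r}[u]+h)\varphi\Big)\,dxdt\geq0
\end{multline*}
for all $k\in\R$, $r>0$ and $0\leq\varphi\in C_c^\infty(Q_T)$.
\end{definition}

Under \emph{A1}--\emph{A3} there is at most one entropy solution. This is due to Alibaud \cite{Alibaud}; see \cite[Section 2]{EJ} for the version with a source. Taking $|k|$ large shows that entropy solutions solve \eqref{eq} in the sense of distributions.

It is convenient to solve \eqref{eq} up to time $T+1$. Let $M:=\|u_0\|_{\infty}+(T+1)\|h\|_{\infty}$. Only the values of $f$ on $[-M,M]$ will matter, so we assume that $f$ has compact support, and we call $L_f$ its Lipschitz constant. Let $f_n$ be the mollification of $f$ at scale $1/n$, and consider
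\begin{equation}\label{visc}
\partial_tu_n+\dv f_n(u_n)=g[u_n]+\tfrac1n\Delta u_n+h,\qquad u_n(\cdot,0)=\omega_{1/n}*u_0.
\end{equation}

\begin{lemma}\label{lem:visc}
Problem \eqref{visc} has a solution $u_n\in C_b^\infty(\overline{Q_{T+1}})$ with $|u_n|\leq M$. If $h=0$, then $\|u_n(\cdot,t)\|_{L^1}\leq\|u_0\|_{L^1}$. The sequence $u_n$ converges in $C([0,T+1];L^1_{\mathrm{loc}}(\R^d))$ to the entropy solution $u$ of \eqref{eq}.
\end{lemma}
\begin{proof}
This is standard, and the argument is recalled in Appendix \ref{app:tech}.
\end{proof}

Constants denoted by $c,C$ may change from line to line, and they never depend on the index of the approximation \eqref{visc}.

We now split $g$. Fix a smooth radial function $0\leq\zeta\leq1$ with $\zeta=0$ on $B_{1/2}$ and $\zeta=1$ outside $B_1$. For $\ell>0$, define the number $\kappa_\ell$ and the probability density $K_\ell$ by
$$\kappa_\ell K_\ell(z)=c_\lambda\zeta(z/\ell)|z|^{-d-\lambda}.$$
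Then $\kappa_\ell=\kappa_1\ell^{-\lambda}$, $K_\ell(z)=\ell^{-d}K_1(z/\ell)$, and
\begin{equation}\label{split}
g[v]=g_\ell[v]-\kappa_\ell v+\kappa_\ell K_\ell*v,
\end{equation}
where
$$g_\ell[v](x):=c_\lambda\int_{|z|<\ell}\big(1-\zeta(z/\ell)\big)\frac{v(x+z)-v(x)}{|z|^{d+\lambda}}\,dz.$$
The operator $g_\ell$ is symmetric, and $g_\ell[v](x)\leq0$ whenever $v\leq v(x)$ on $B_\ell(x)$. Moreover,
\begin{equation}\label{kernel}
|g_\ell[v](x)|\leq C\ell^{1-\lambda}\sup_{B_\ell(x)}|\nabla v|,\qquad
\kappa_\ell|D^kK_\ell(z)|\leq \frac{C_k}{(\ell+|z|)^{d+k+\lambda}}.
\end{equation}

\section{BV-regularization for general fluxes}
Our first result bounds the integral of the local oscillation.

\begin{theorem}\label{thm:smoothing}\emph{(Smoothing)}
Let $u$ be the entropy solution of \eqref{eq}, and let $0<t\leq T+1$.
\begin{itemize}
\item[\emph{a)}] There is a constant $C$, depending only on $d,\lambda,T,M,L_f$ and $\|\nabla h\|_\infty$, such that, for all $x_0\in\R^d$ and $\rho>0$,
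\begin{equation}\label{osc}
\int_{B_1(x_0)}\osc_\rho u(x,t)\,dx\leq C\rho\, t^{-1/\lambda}.
\end{equation}
In particular, $u(\cdot,t)\in BV_{\mathrm{loc}}(\R^d)$.
\item[\emph{b)}] Let $h=0$ and $u_0\in L^1(\R^d)$. There is a constant $C$, depending only on $d$ and $\lambda$, such that, for all $0<\rho\leq t^{1/\lambda}$,
$$|u(\cdot,t)|_{BV(\R^d)}+\frac1\rho\int_{\R^d}\osc_\rho u(x,t)\,dx\leq Ct^{-1/\lambda}\|u_0\|_{L^1(\R^d)}.$$
\end{itemize}
The same estimates hold for $u_n$.
\end{theorem}

The power $t^{-1/\lambda}$ is optimal already for $f=0$. When $d\geq2$, estimate \eqref{osc} is stronger than a BV bound. It shows that $u(\cdot,t)$ has a representative which is continuous at almost every point, whereas a BV function need not be essentially continuous anywhere. The proof of our main result needs this stronger form.

\begin{proof}
Let $\overline u(x,t)$ and $\underline u(x,t)$ be the maximum and the minimum of $u_n(x+z,t)$ over $|z|\leq\rho$. The function $\overline u$ is Lipschitz continuous, and it is semiconvex in $x$. By the theorems of Rademacher and Alexandrov, for a.e.~$t$ and a.e.~$x$ it is differentiable at $(x,t)$ and twice differentiable in $x$. Fix such a point and a maximizing $z$. The nonnegative function $\overline u-u_n(\cdot+z,\cdot)$ vanishes at $(x,t)$. Hence its first derivatives vanish there, while $\Delta$ and $g_\ell$ applied to it are nonnegative. By \eqref{visc} and \eqref{split}, for every $\ell>0$,
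\begin{equation}\label{sub}
\partial_t\overline u+\dv f_n(\overline u)-g_\ell[\overline u]-\tfrac1n\Delta\overline u+\kappa_\ell\overline u\leq\max_{|z|\leq\rho}\,(\kappa_\ell K_\ell*u_n+h)(x+z,t).
\end{equation}
By semiconvexity, the singular part of the measure $\Delta\overline u$ is nonnegative. Thus, for a.e.~$t$, inequality \eqref{sub} holds in $\mathcal D'(\R^d)$ for all $\ell>0$. The function $\underline u$ satisfies the opposite inequality, with a minimum on the right-hand side.

We subtract the two inequalities and integrate against the weight
$$\phi_R(x):=\big(1+|x-x_0|^2/R^2\big)^{-(d+\lambda)/2},\qquad R\geq1.$$
By Lemma \ref{lem:weight}, $|\nabla\phi_R|+|\Delta\phi_R|+|g_\ell[\phi_R]|\leq CR^{-\lambda}\phi_R$ uniformly in $\ell$. Since $|f_n(\overline u)-f_n(\underline u)|\leq L_f(\overline u-\underline u)$, the Lipschitz function $E(t):=\int_{\R^d}\osc_\rho u_n\,\phi_R\,dx$ satisfies
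\begin{equation*}
E'+\kappa_\ell E\leq\beta_RE+S,\qquad S:=\int_{\R^d}\big(\kappa_\ell\osc_\rho(K_\ell*u_n)+\osc_\rho h\big)\phi_R\,dx,
\end{equation*}
where $\beta_R:=C(1+L_f)R^{-\lambda}$. At time $t$ we choose $\ell$ so that $\kappa_\ell=\gamma/t$, where $\gamma:=(d+2)/\lambda$. Then $\ell=ct^{1/\lambda}$ and $(t^\gamma E)'\leq\beta_Rt^\gamma E+t^\gamma S$. Since $E$ is bounded,
\begin{equation}\label{gronwall}
E(t)\leq e^{\beta_Rt}\,t^{-\gamma}\int_0^ts^\gamma S(s)\,ds.
\end{equation}

To prove \emph{a}, take $R=1$. Since $|\nabla K_\ell*u_n|\leq CM/\ell$, we have $S(s)\leq C\rho(s^{-1-1/\lambda}+1)$, and \eqref{gronwall} gives \eqref{osc} for $u_n$.

To prove \emph{b}, note that $\osc_\rho(K_\ell*u_n)\leq(\osc_\rho K_\ell)*|u_n|$. By \eqref{kernel} and scaling, $\|\osc_\rho K_\ell\|_{L^1}\leq C(\rho/\ell)(1+\rho/\ell)^d$. Therefore
$$S(s)\leq Cs^{-1}\big(\rho s^{-1/\lambda}+(\rho s^{-1/\lambda})^{d+1}\big)\|u_0\|_{L^1}.$$
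We insert this in \eqref{gronwall} and let $R\to\infty$. Then $\beta_R\to0$, and we obtain the oscillation bound in \emph{b} for $u_n$.

For fixed $x$, the quantity $\osc_\rho v(x)$ is lower semicontinuous under $L^1_{\mathrm{loc}}$-convergence of $v$. Hence Fatou's lemma transfers both bounds to $u$. The BV bounds follow since $|v(x+z)-v(x)|\leq\osc_\rho v(x)$ for a.e.~$x$ whenever $|z|<\rho$.
\end{proof}

\section{A local regularity criterion}
In this section we show that a solution is regular wherever its oscillation is small on average in time. After a change of scale and of frame, \eqref{visc} will take the form
\begin{equation}\label{resc}
\partial_tv+b\cdot\nabla v=g[v]+\nu\Delta v+H\quad\text{in }\R^d\times[-3,1],
\end{equation}
where $0\leq\nu\leq1$ and
$$b(x,t)=F(v(x,t))-\int_{B_1}\omega(z)F(v(z,t))\,dz.$$
Here $F:\R\to\R^d$ is smooth with $|F'|\leq1$, and $v,H$ are smooth and bounded together with their derivatives.

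\begin{proposition}\label{prop:eps}\emph{($\epsilon$-regularity)}
There is a number $\epsilon_0\in(0,1]$, depending only on $d$ and $\lambda$, with the following property. Let $v$ solve \eqref{resc}, and let $m$ be a continuous function such that $\int_{-3}^1m\,dt\leq\epsilon_0$ and
\begin{equation}\label{hyp}
\osc_7v(0,t)+\int_{\R^d}\frac{|v(z,t)-v(0,t)|}{(1+|z|)^{d+1+\lambda}}\,dz+\|\nabla H(\cdot,t)\|_\infty\leq m(t).
\end{equation}
Then, for all $k\geq1$,
$$|D^kv|\leq C_k\quad\text{in }B_{1/2}\times[-\tfrac12,1].$$
Here $C_1=1$, and $C_k$ depends only on $d,\lambda,k$ and on $\|F^{(j)}\|_\infty$, $\|D^jH\|_\infty$ for $2\leq j\leq k$.
\end{proposition}

The constants depend neither on $\nu$ nor on $\|v\|_\infty$. The latter point is essential, because for $\lambda<1$ the natural scaling makes $\|v\|_\infty$ large.

\begin{proof}
Let $a(t):=\int_{-3}^tm\,ds\in[0,1]$. Note that
\begin{equation}\label{drift}
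|b|\leq m\ \text{ in }B_7,\qquad|b(x,t)-b(y,t)|\leq|v(x,t)-v(y,t)|.
\end{equation}
In the first two steps, all constants depend only on $d$ and $\lambda$. We often omit the variable $t$.

\emph{Step 1: the oscillation is small at all later times.} We prove that, for some $C_0\geq1$,
\begin{equation}\label{small}
\osc_4v(0,t)<\delta:=C_0\epsilon_0\quad\text{for all }t\in[-2,1].
\end{equation}
Let $\chi(x,t):=\chi_0(|x|+a(t))^2$, where $\chi_0$ is smooth and nonincreasing, $\chi_0=1$ on $(-\infty,5]$ and $\chi_0=0$ on $[6,\infty)$. Then $\chi=1$ in $B_4$, $\chi=0$ outside $B_6$, $|\nabla\chi|^2\leq C\chi$ and $|\Delta\chi|\leq C$. Moreover, $\chi_t=-m|\nabla\chi|$, so that $\chi_t+b\cdot\nabla\chi\leq0$. Set
$$\Phi(x,y,t):=\chi(x,t)\chi(y,t)\big(v(x,t)-v(y,t)\big),$$
and suppose that $\Phi(\cdot,\cdot,t)$ has a positive maximum at $(x,y)$. Let $w:=v-v(y)$. Then $|w|\leq m$ in $B_7$, and $\chi w$ has a positive maximum at $x$. At this point $\chi\nabla v=-w\nabla\chi$, and thus
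\begin{align*}
w\chi_t-\chi b\cdot\nabla v&=w(\chi_t+b\cdot\nabla\chi)\leq0,\\
\chi\Delta v&\leq w\big(2|\nabla\chi|^2/\chi-\Delta\chi\big)\leq Cm,\\
\chi g_1[v]&\leq g_1[\chi w]+C\int_{|z|<1}\frac{|z|\,|w(x+z)|}{|z|^{d+\lambda}}\,dz\leq Cm.
\end{align*}
The same inequalities hold at $y$, with $-v$ and $v(x)-v$ in place of $v$ and $w$. By \eqref{kernel} and \eqref{hyp}, $|\nabla K_1*v|+|\nabla H|\leq Cm$ in $B_6$. Hence \eqref{resc} and \eqref{split} with $\ell=1$ give $\partial_t\Phi(x,y,t)\leq Cm(t)$.

It follows that the nonnegative Lipschitz function $t\mapsto\max\Phi(\cdot,\cdot,t)$ has derivative at most $Cm$ almost everywhere. This function is bounded by $m$, so it is at most $\epsilon_0$ at some time in $[-3,-2]$. This proves \eqref{small}.

\emph{Step 2: the Lipschitz estimate.} Fix $t_1\in[-1,1]$. Let $N:=2+2/\lambda$ and
\begin{gather*}
s(x,t):=\big(|x|+a(t)-2\big)^+,\qquad\psi(x,t):=\delta\big((t_1-t)^N+s(x,t)^N\big),\\
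L(t):=C_*\int_{t_1-1}^t(\delta+m(t'))\,dt',
\end{gather*}
where $C_*=C_*(d,\lambda)$ is chosen below. Since $L\leq2C_*\delta$ on $[t_1-1,t_1]$, we can then take $\epsilon_0$ so small that $L^2\leq\delta\leq1$. We claim that
\begin{equation}\label{barrier}
v(x,t)-v(y,t)<L(t)|x-y|+\psi(x,t)+\psi(y,t)
\end{equation}
for all $x,y\in\overline{B_4}$ and $t\in[t_1-1,t_1)$. Since $\psi(\cdot,t_1)=0$ in $B_1$, the limit $t\to t_1$ in \eqref{barrier} gives $|\nabla v|\leq1$ in $B_1\times[-1,1]$.

By \eqref{small}, inequality \eqref{barrier} holds at time $t_1-1$. Assume that it first fails at a time $t<t_1$, with equality at $(x,y)$. Set
$$\xi:=|x-y|,\qquad\Psi:=\psi(x)+\psi(y),\qquad\sigma:=\max\{t_1-t,\,s(x),\,s(y)\}.$$
Then $v(x)-v(y)=L\xi+\Psi$ and $0<\delta\sigma^N\leq\Psi<\delta$. Hence $\xi>0$, $\sigma<1$ and $x,y\in B_3$. Since $t$ is the first time of contact and $\psi_t=m|\nabla\psi|-N\delta(t_1-t)^{N-1}$,
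\begin{equation}\label{time}
v_t(x)-v_t(y)\geq L'\xi+m\big(|\nabla\psi(x)|+|\nabla\psi(y)|\big)-C\sigma^{-2}\Psi.
\end{equation}
We bound the left-hand side from above by means of \eqref{resc} and \eqref{split}, with a length $\ell\leq\sigma$ to be chosen.

We start with the transport term. With $e:=(x-y)/\xi$, we have $\nabla v(x)=Le+\nabla\psi(x)$ and $\nabla v(y)=Le-\nabla\psi(y)$. By \eqref{drift},
\begin{equation}\label{transport}
-b\cdot\nabla v(x)+b\cdot\nabla v(y)\leq L(L\xi+\Psi)+m\big(|\nabla\psi(x)|+|\nabla\psi(y)|\big).
\end{equation}

Next, the function $z\mapsto(v-\psi)(x+z)-(v+\psi)(y+z)$ attains its maximum over $B_1$ at $z=0$. Writing $\mathcal A:=g_\ell+\nu\Delta$ and using \eqref{kernel}, we find that
\begin{equation}\label{short}
\mathcal Av(x)-\mathcal Av(y)\leq\mathcal A\psi(x)+\mathcal A\psi(y)\leq C\delta\sigma^{N-2}\leq C\sigma^{-2}\Psi.
\end{equation}

To treat the long jumps, let $\tilde v$ be the function
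$$z\mapsto\min_{z'\in\overline{B_4}}\big(v(z')+\psi(z')+L|z-z'|\big),$$
truncated from above and below so that its values lie in the interval $v(\overline{B_4})$. It is $L$-Lipschitz on $\R^d$. Since \eqref{barrier} holds at time $t$ with $\leq$ in place of $<$, we have $|v-\tilde v|\leq\psi$ in $B_4$. Outside $B_4$ we use $|v-\tilde v|\leq|v-v(0)|+m$. Let $p$ lie on the segment $[x,y]$. Then $p\in B_3$, and $s(p)\leq\sigma$ by convexity, so that $\psi(z)\leq C\delta(\sigma^N+|z-p|^N)$. By \eqref{kernel} and \eqref{hyp},
\begin{align*}
\kappa_\ell|\nabla K_\ell*(v-\tilde v)(p)|&\leq C\delta\int_{B_4}\frac{\sigma^N+|z-p|^N}{(\ell+|z-p|)^{d+1+\lambda}}\,dz+Cm\\
&\leq C\big(\delta\sigma^N\ell^{-1-\lambda}+\delta+m\big).
\end{align*}
Since $K_\ell$ is a probability density, $K_\ell*\tilde v$ is $L$-Lipschitz. Its contribution $\kappa_\ell L\xi$ is therefore cancelled by the damping term, and we get
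\begin{equation}\label{long}
\begin{split}
&\kappa_\ell(K_\ell*v-v)(x)-\kappa_\ell(K_\ell*v-v)(y)\\
&\qquad\leq-\kappa_\ell\Psi+C\big(\delta\sigma^N\ell^{-1-\lambda}+\delta+m\big)\xi.
\end{split}
\end{equation}

Finally, $H(x)-H(y)\leq m\xi$. We combine this with \eqref{time}--\eqref{long} and $L^2\leq\delta\leq1$ to obtain
$$C_*(\delta+m)\xi\leq C'\big(\delta\sigma^N\ell^{-1-\lambda}+\delta+m\big)\xi+\big(C'\sigma^{-2}-\kappa_\ell\big)\Psi,$$
where $C'$ does not depend on $C_*$ or $\ell$. Choose $\ell=\theta\sigma^{2/\lambda}$, with $\theta\in(0,1]$ such that $\kappa_1\theta^{-\lambda}\geq C'$. Then the last term is nonpositive, and $\sigma^N\ell^{-1-\lambda}=\theta^{-1-\lambda}$. We reach a contradiction by fixing $C_*>C'(1+\theta^{-1-\lambda})$. This proves \eqref{barrier}.

\emph{Step 3: higher derivatives.} Let $r_k:=\frac12+2^{-k}$ and $P_k:=B_{r_k}\times(-r_k,1]$. We show by induction that $D^kv$ is bounded in $P_k$. The case $k=1$ is Step 2, so let $k\geq2$. We now take a smooth cutoff $0\leq\chi\leq1$ which equals one in $P_k$ and is supported in $P_{k-1}$, and we set $N:=2(k+\lambda)/\lambda$ and
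$$\Theta(t):=\max_{x\in\R^d,\,|\alpha|=k}\chi(x,t)^N|\partial^\alpha v(x,t)|.$$
Suppose that $\Theta(t)>0$ is attained at $(x,\alpha)$. Let $\sigma:=\chi(x,t)$ and $w:=\pm\partial^\alpha v$, with the sign for which $w(x,t)>0$. At $(x,t)$, all derivatives of $v$ of order $k$ are bounded by $w$.

We apply $\pm\partial^\alpha$ to \eqref{resc}. Each term of $\partial^\alpha(b\cdot\nabla v)-b\cdot\nabla\partial^\alpha v$ is a derivative of $F$ times a product of derivatives of $v$, whose orders lie between $1$ and $k$ and add up to $k+1$. At most one of them has order $k$. By induction, these terms are bounded by $C(1+w)$ at $(x,t)$. For $\ell\leq1$, we also have $\kappa_\ell|\partial^\alpha K_\ell*v(x)|\leq C(\ell^{-k-\lambda}+m)$ by \eqref{kernel}, \eqref{hyp} and \eqref{small}.

If $\ell\leq c\sigma$ with $c$ small, then $\chi\geq\sigma/2$ in $B_\ell(x)$. In this ball $w\leq w(x)\sigma^N\chi^{-N}$, with equality at $x$. Since $|b(x)|\leq1$ by \eqref{small}, it follows that
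$$-b\cdot\nabla w+g_\ell[w]+\nu\Delta w\leq C\sigma^{-2}w\quad\text{at }(x,t).$$
Altogether, at $(x,t)$,
$$\partial_t(\chi^Nw)\leq\sigma^N\Big(\big(C\sigma^{-2}-\kappa_\ell\big)w+C\ell^{-k-\lambda}+Cm\Big).$$
With $\ell=\theta\sigma^{2/\lambda}$ and $\theta$ small, the right-hand side is at most $C(1+m)$. Hence $\Theta'\leq C(1+m)$ almost everywhere. Since $\Theta(-1)=0$, the function $\Theta$ is bounded, and the induction is complete.
\end{proof}

\section{Partial regularity}
We can now state our main result. For a set $\Sigma\subset Q_T$, let $\Sigma_t:=\{x:(x,t)\in\Sigma\}$.

\begin{theorem}\label{thm:partial}\emph{(Partial regularity)}
Let $f\in C^2$, and let $u$ be the entropy solution of \eqref{eq}. There are a relatively closed set $\Sigma\subset Q_T$ and a constant $C$ with the following properties.
\begin{itemize}
\item[\emph{i)}] The function $u$ is locally Lipschitz continuous in $Q_T\setminus\Sigma$.
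\item[\emph{ii)}] If $f\in C^\infty$, then $D^ku$ and $\partial_tD^ku$ are continuous in $Q_T\setminus\Sigma$ for all $k\geq0$, and \eqref{eq} holds there in the classical sense.
\item[\emph{iii)}] For all $x_0\in\R^d$, $t\in(0,T)$ and $r\in(0,1]$,
$$\big|\{x\in B_1(x_0):\dist((x,t),\Sigma)<r\}\big|\leq Ct^{-1/\lambda}r^\lambda.$$
\end{itemize}
In particular, $\mathcal H^{d-\lambda}(\Sigma_t\cap B_1(x_0))\leq Ct^{-1/\lambda}$ for every $t\in(0,T)$, and $\Sigma$ has locally finite $\mathcal H^{d+1-\lambda}$-measure in $Q_T$.
\end{theorem}

Thus, at every positive time, the solution is regular on an open set of full measure, and its singular set has Minkowski dimension at most $d-\lambda$. There is no such result for pure conservation laws, where shocks can be dense even for Burgers' equation.

We deduce the theorem from a quantitative statement. Given constants $C_k$, let us call a point $(x,t)$ \emph{$r$-regular} if the open space-time ball with center $(x,t)$ and radius $r$ lies in $Q_{T+1}$ and, in this ball,
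\begin{equation}\label{regular}
|D^ku|\leq C_kr^{1-\lambda-k}.
\end{equation}
We require \eqref{regular} for all $k\geq1$ when $f\in C^\infty$, and only for $k=1$ otherwise.

\begin{proposition}\label{prop:quant}
Let $f\in C^2$. There are constants $C$ and $C_k$ such that, for all $x_0\in\R^d$, $t_0\in(0,T)$ and $r\in(0,1]$, the point $(x,t_0)$ is $r$-regular for all $x\in B_1(x_0)$ outside a set of measure at most $Ct_0^{-1/\lambda}r^\lambda$.
\end{proposition}

\begin{proof}
Let $\Gamma:=1+\|f''\|_\infty$ and $\tau:=r^\lambda$. It is enough to prove $cr$-regularity, for a fixed $c>0$, when $\tau\leq t_0/6$ and $r\leq r_0$ for a fixed $r_0\in(0,1]$. Indeed, for the remaining radii $t_0^{-1/\lambda}r^\lambda$ is bounded from below, and the claim is trivial for $C$ large. Let
$$I:=[t_0-3\tau,t_0+\tau]\subset[t_0/2,T+1],\qquad n\geq r^{\lambda-2},$$
and define the continuous function
$$\mu(x,t):=r^\lambda\int_r^\infty\osc_\rho u_n(x,t)\,\frac{d\rho}{\rho^{2+\lambda}}.$$
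By Theorem \ref{thm:smoothing},
\begin{equation}\label{mu1}
\int_{B_1(y)}\mu(x,t)\,dx\leq Ct_0^{-1/\lambda}\quad\text{for all }y\in\R^d,\ t\in I.
\end{equation}
Since $\osc_\rho u_n$ is nondecreasing in $\rho$, polar coordinates give
\begin{equation}\label{mu2}
\osc_{7r}u_n(x,t)+\int_{\R^d}\frac{|u_n(x+rz,t)-u_n(x,t)|}{(1+|z|)^{d+1+\lambda}}\,dz\leq\bar Cr\mu(x,t),
\end{equation}
where $\bar C=\bar C(d,\lambda)$. The smooth vector field $V:=\omega_r*f_n'(u_n)$ satisfies $|V|\leq L_f$ and
$$|\dv V|\leq C\Gamma r^{-1}\osc_ru_n\leq C\Gamma\mu.$$
Let $X(t;x)$ be its flow, with $X(t_0;x)=x$. We set $\epsilon:=\epsilon_0/(2\bar C\Gamma)$ and
$$E_n:=\Big\{x\in B_1(x_0):\int_I\mu(X(t;x),t)\,dt>\epsilon\Big\}.$$

\emph{The set $E_n$ is small.} For $x\in E_n$, there is an interval $I'\subset I$ containing $t_0$ over which the integral of $\mu(X(t;x),t)$ equals $\epsilon$. For $t\in I'$, the Jacobian of the flow satisfies
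$$\det D_xX(t;x)=\exp\int_{t_0}^t\dv V(X(s;x),s)\,ds\geq e^{-C\Gamma\epsilon}.$$
We change variables and use \eqref{mu1} to get
\begin{align*}
\epsilon e^{-C\Gamma\epsilon}|E_n|&\leq\int_I\int_{B_1(x_0)}\mu(X(t;x),t)\det D_xX(t;x)\,dxdt\\
&\leq\int_I\int_{B_{1+3L_f}(x_0)}\mu(y,t)\,dydt\leq Ct_0^{-1/\lambda}r^\lambda.
\end{align*}

\emph{Regularity outside $E_n$.} Let $x\in B_1(x_0)\setminus E_n$, and set
$$v(y,s):=\Gamma r^{\lambda-1}u_n\big(X(t;x)+ry,\,t\big),\qquad t=t_0+\tau s,\quad s\in[-3,1].$$
This function solves \eqref{resc} with $\nu=r^{\lambda-2}/n\leq1$ and
$$F(v)=r^{\lambda-1}f_n'\big(r^{1-\lambda}v/\Gamma\big),\qquad H(y,s)=\Gamma r^{2\lambda-1}h\big(X(t;x)+ry\big).$$
We have $|F'|\leq1$. Since $r\leq1$, we also have $|D^jH|\leq\Gamma\|D^jh\|_\infty$ and, when $f$ is smooth, $|F^{(j)}|\leq\|f^{(j+1)}\|_\infty$ for all $j\geq1$. By \eqref{mu2}, condition \eqref{hyp} holds with
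$$m(s):=\bar C\Gamma\tau\,\mu(X(t;x),t)+\Gamma r^{2\lambda}\|\nabla h\|_\infty.$$
If $r_0$ is small, then $\int_{-3}^1m\,ds\leq\epsilon_0/2+4\Gamma r^{2\lambda}\|\nabla h\|_\infty\leq\epsilon_0$. Proposition \ref{prop:eps} now gives $|D^ku_n|\leq C_kr^{1-\lambda-k}$, for the relevant values of $k$, in the tube
$$\{(y,t):|y-X(t;x)|<r/2,\ |t-t_0|\leq\tau/2\}.$$
Since $r\leq\tau$ and $|V|\leq L_f$, this tube contains the space-time ball with center $(x,t_0)$ and radius $cr$, where $c:=1/(4+4L_f)$.

\emph{Passage to the limit.} By Fatou's lemma, the set $E:=\liminf_nE_n$ has measure at most $Ct_0^{-1/\lambda}r^\lambda$. If $x\in B_1(x_0)\setminus E$, then $x\notin E_n$ for infinitely many $n$. The ball found above does not depend on $n$, so the derivative bounds pass to the limit $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
For each $r\in(0,1]$ and each $r$-regular point, take the open ball of radius $r$ about that point. Let $\Sigma$ be the complement in $Q_T$ of the union of these balls. Item \emph{iii} follows from Proposition \ref{prop:quant}.

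Outside $\Sigma$ the gradient $\nabla u$ is locally bounded. By \eqref{split} with $\ell$ small, so is $g[u]$. The equation then bounds $\partial_tu$, which proves item \emph{i}. If $f$ is smooth, the same argument shows that every $D^ku$ is locally Lipschitz outside $\Sigma$. Moreover, $D^kK_\ell*u$ is continuous, since $u$ is bounded and belongs to $C([0,T];L^1_{\mathrm{loc}}(\R^d))$. Hence $D^kg[u]$ is continuous outside $\Sigma$, and item \emph{ii} follows from the equation.

By item \emph{iii}, a maximal $2r$-separated subset of $\Sigma_t\cap B_1(x_0)$ has at most $Ct^{-1/\lambda}r^{\lambda-d}$ points. The balls of radius $2r$ about these points cover $\Sigma_t\cap B_1(x_0)$, and this gives the bound on $\mathcal H^{d-\lambda}$. The claim about $\Sigma$ is obtained in the same way, after integrating item \emph{iii} in time.
\end{proof}

We close this section with a consequence for the piecewise polynomial spaces used in the DG method.

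\begin{corollary}\label{cor:approx}
Let $d=1$, $f\in C^\infty$ and $t\in(0,T)$, and let $k>\lambda/(1-\lambda)$ be an integer. There is a constant $C$ such that, for every $N\geq1$, one can find a partition of $(0,1)$ into at most $N$ intervals and a piecewise polynomial $\tilde u$ of degree at most $k$ on it with
$$\|u(\cdot,t)-\tilde u\|_{L^1(0,1)}\leq CN^{-1/(1-\lambda)}.$$
\end{corollary}

A BV bound alone gives only the order $N^{-1}$. The corollary concerns best approximation; it is not an error estimate for a particular scheme.

\begin{proof}
Fix a dyadic number $r\leq1$. We bisect $(0,1)$ repeatedly, and stop at an interval of length $s$ if it contains a point $x$ with $(x,t)$ $s$-regular, or if $s=r$. By Proposition \ref{prop:quant}, at most $Cs^{\lambda-1}$ intervals of length $s$ are produced.

On the intervals of length $r$ we use the mean value of $u$. By Theorem \ref{thm:smoothing}, their total error is at most $r|u(\cdot,t)|_{BV(0,1)}\leq Cr$. Now fix $\gamma$ with $1/(k+1)<\gamma<1-\lambda$. We divide each final interval of length $s>r$ into $n_s:=\lceil(s/r)^\gamma\rceil$ equal parts, and use Taylor polynomials on them. By \eqref{regular}, the error on such an interval is at most $Cs^{2-\lambda}n_s^{-k-1}$. Summing over dyadic $s\geq r$, we obtain the total error $C\sum_ssn_s^{-k-1}\leq Cr$ with $C\sum_ss^{\lambda-1}n_s\leq Cr^{\lambda-1}$ intervals.
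\end{proof}

\section{Optimality of the dimension}
One might expect the singular set to have the dimension $d-1$ of a shock. Under the assumptions of Theorem \ref{thm:partial}, this is false.

\begin{theorem}\label{thm:sharp}\emph{(Optimality)}
Let $d\geq1$, $\lambda\in(0,1)$ and $s<d-\lambda$. There exist $f\in C^2$, $h\in C_b^\infty(\R^d)$, a stationary entropy solution $U$ of \eqref{eq}, and a closed set $\mathcal C\subset\R^d$ of Hausdorff dimension larger than $s$, such that $U$ is not Lipschitz continuous in any neighborhood of any point of $\mathcal C$.
\end{theorem}

It is enough to treat $d=1$, since $g$ acts on functions of $x_1$ as the one-dimensional operator. We build an increasing profile $U$ first, and then read off the flux from the equation.

If $U$ is absolutely continuous and $U'\in L^1(\R)$, Fubini's theorem gives $g[U]=\mathcal S[U']$, where
$$\mathcal S[q](x):=\frac{c_\lambda}{\lambda}\int_\R\frac{\sgn(y-x)}{|y-x|^\lambda}\,q(y)\,dy.$$
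The operator $\mathcal S$ is continuous from $L^1(\R)$ to $L^1_{\mathrm{loc}}(\R)$. Its inverse has symbol $-i\xi|\xi|^{-\lambda}$, and it is given by
$$\mathcal T[\varphi](x):=c'_\lambda\int_\R\frac{\sgn z}{|z|^{2-\lambda}}\big(\varphi(x-z)-\varphi(x)\big)\,dz$$
for a suitable $c_\lambda'>0$. Thus $\mathcal S\mathcal T\varphi=\mathcal T\mathcal S\varphi=\varphi$ for $\varphi\in C_c^\infty(\R)$. The operator $\mathcal T$ is homogeneous of order $1-\lambda$ and bounded from $W^{1,\infty}(\R)$ to $L^\infty(\R)$. From now on, let $w(x):=(1+x^2)^{-1}$.

\begin{lemma}\label{lem:gen}
There is a number $c_1\in(0,1)$, depending only on $\lambda$, with the following property. Let $N\geq2$ be an integer, $0<\varepsilon<1/(4N)$ and $x_j:=-1+(2j-1)/N$ for $j=1,\ldots,N$. Then there is a smooth function $\varphi$, with integral zero and with compact support in $(-1,1)\setminus\bigcup_j[x_j-\varepsilon,x_j+\varepsilon]$, such that
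\begin{equation}\label{gen}
\mathcal T[\varphi](x)\geq\frac{c_1}{N\varepsilon}\sum_{j=1}^Nw\Big(\frac{x-x_j}{\varepsilon}\Big)-\frac12w(x)\quad\text{for all }x\in\R.
\end{equation}
\end{lemma}
\begin{proof}
The proof is given in Appendix \ref{app:gen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We choose
$$\varepsilon:=\Big(\frac{c_1}{2N}\Big)^{1/(1-\lambda)},\qquad\Lambda:=\frac{c_1}{N\varepsilon},\qquad\text{so that}\qquad N\Lambda\varepsilon=c_1<1,\quad\Lambda\varepsilon^\lambda=2.$$
For $N$ large, Lemma \ref{lem:gen} applies. In this proof constants may depend on $N$, but not on the generation $n$ defined next.

Let $\mathcal J_0:=\{[-1,1]\}$. We obtain $\mathcal J_{n+1}$ from $\mathcal J_n$ by placing in each interval a rescaled copy of the family $\{[x_j-\varepsilon,x_j+\varepsilon]\}_{j}$. Thus $\mathcal J_n$ consists of $N^n$ disjoint intervals $J$ of radius $\varepsilon^n$, whose centers we call $x_J$. They define a self-similar Cantor set $\mathcal C$ of dimension
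$$\frac{\log N}{\log(1/\varepsilon)}=(1-\lambda)\frac{\log N}{\log(2N/c_1)},$$
which exceeds $s$ for $N$ large.

\emph{The profile.} For a function $q$ and $J\in\mathcal J_n$, let $q_J(x):=q((x-x_J)/\varepsilon^n)$. We define
\begin{gather*}
W_n:=\Lambda^n\sum_{J\in\mathcal J_n}w_J,\qquad W:=\sum_{n\geq0}W_n,\\
\varrho:=w+\sum_{n\geq0}\Lambda^n\sum_{J\in\mathcal J_n}(\mathcal T[\varphi])_J,\qquad G:=\sum_{n\geq0}(\Lambda\varepsilon^{1-\lambda})^n\sum_{J\in\mathcal J_n}\varphi_J.
\end{gather*}
The functions $\varphi_J$ have pairwise disjoint supports, none of which meets $\mathcal C$. Since $\varphi$ has integral zero, $\mathcal T[\varphi]$ decays like $|x|^{\lambda-3}$ and its derivative like $|x|^{\lambda-4}$. In particular,
\begin{equation}\label{decay}
|\mathcal T[\varphi](x)|+(1+|x|)\,|\mathcal T[\varphi]'(x)|\leq Cw(x).
\end{equation}
As $\|W_n\|_{L^1}=\pi c_1^n$, the series for $W$ and $\varrho$ converge in $L^1(\R)$. On a compact set disjoint from $\mathcal C$ we have $W_n\leq C(c_1\varepsilon)^n$, and \eqref{decay} shows that the series for $\varrho$ converges in $C^1$ there. We rescale \eqref{gen} to each interval $J$ and sum, to get
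\begin{equation}\label{lower}
\varrho\geq W_0+\sum_{n\geq0}\Big(W_{n+1}-\frac12W_n\Big)=\frac12W\quad\text{in }\R\setminus\mathcal C.
\end{equation}

Hence $U(x):=\int_{-\infty}^x\varrho\,dy$ is bounded, absolutely continuous and strictly increasing. By \eqref{lower}, $U'\geq\Lambda^n/4$ a.e.~in each $J\in\mathcal J_n$. Since $\Lambda>1$, the function $U$ is not Lipschitz near any point of $\mathcal C$. Applying $\mathcal S$ to $\varrho$ term by term, we find that
\begin{equation}\label{stat}
g[U]+h=G\quad\text{a.e., where }h:=-\mathcal S[w]\in C_b^\infty(\R).
\end{equation}

\emph{The flux.} Let $J\in\mathcal J_n$, and let $x$ lie in the support of $\varphi_J$. Then $x$ is at distance at least $c\varepsilon^n$ from all intervals of $\mathcal J_{n+1}$. Therefore $\varepsilon^{n'}+|x-x_{J'}|\geq c\varepsilon^n$ for all $n'\geq0$ and $J'\in\mathcal J_{n'}$. By \eqref{decay} and \eqref{lower},
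$$|\varrho'(x)|\leq C\varepsilon^{-n}W(x)\leq C\varepsilon^{-n}\varrho(x),\qquad\varrho(x)\geq\Lambda^n/4.$$
Thus the function $a_J:=(\Lambda\varepsilon^{1-\lambda})^n\varphi_J/\varrho$ satisfies
$$\frac{|a_J'|}{\varrho}\leq C\frac{(\Lambda\varepsilon^{1-\lambda})^n\varepsilon^{-n}}{\Lambda^{2n}}=C(\Lambda\varepsilon^\lambda)^{-n}=C2^{-n}.$$
The functions $a_J\circ U^{-1}$, extended by zero, are therefore of class $C^1$ with derivatives bounded by $C2^{-n}$. Their supports are disjoint and lie in $U([-1,1])$. Hence the series
$$f':=\sum_{n\geq0}\sum_{J\in\mathcal J_n}a_J\circ U^{-1}$$
converges in $C^1$, and it defines a flux $f\in C^2$. By \eqref{stat},
$$\partial_xf(U)=f'(U)\varrho=G=g[U]+h\quad\text{a.e.}$$
We multiply this identity by $\sgn(U-k)$. The chain rule for absolutely continuous functions and the inequality $\sgn(U-k)g^{\leq r}[U]\leq g^{\leq r}[|U-k|]$ show that $U$ satisfies Definition \ref{def:entropy}.
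\end{proof}

\appendix

\section{Technical lemmas}\label{app:tech}

\begin{lemma}\label{lem:weight}
Let $\phi_R(x)=(1+|x-x_0|^2/R^2)^{-(d+\lambda)/2}$ with $R\geq1$. There is a constant $C=C(d,\lambda)$ such that
$$|\nabla\phi_R(x)|+|\Delta\phi_R(x)|+\int_{\R^d}\frac{|\phi_R(x+z)-\phi_R(x)|}{|z|^{d+\lambda}}\,dz\leq CR^{-\lambda}\phi_R(x).$$
\end{lemma}
\begin{proof}
By scaling we may take $x_0=0$ and $R=1$, and only the integral needs an argument. For $|z|\leq(1+|x|)/2$, the numerator is at most $C|z|\phi_1(x)/(1+|x|)$, so this region contributes at most $C\phi_1(x)$. The remaining region contributes at most $C\phi_1(x)+C\|\phi_1\|_{L^1}(1+|x|)^{-d-\lambda}\leq C\phi_1(x)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:visc}]
The operator $g$ is bounded from $C_b^{k+1}$ to $C_b^k$, and all derivatives of $f_n$ are bounded. Duhamel's formula for the heat equation and a contraction argument therefore give a local smooth solution of \eqref{visc}. The same formula and Gronwall's lemma bound its $C_b^k$-norms, for $k=1,2,\ldots$ in turn, on bounded time intervals. Hence the solution is global. The maximum principle gives $|u_n|\leq M$.

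By Kato's inequality, the function $Z:=|u_n(\cdot+z,\cdot)-u_n|$ satisfies
$$\partial_tZ+\dv q\leq g[Z]+\tfrac1n\Delta Z+|z|\|\nabla h\|_\infty$$
in the sense of distributions, for a vector field $q$ with $|q|\leq L_fZ$. By Lemma \ref{lem:weight} and Gronwall's lemma,
$$\int_{\R^d}Z(x,t)\phi_1(x)\,dx\leq C\int_{\R^d}|u_0(x+z)-u_0(x)|\phi_1(x)\,dx+C|z|,$$
and the right-hand side tends to zero with $z$. When $h=0$, the same argument applies to $|u_n|$ with the weight $\phi_R$, and the limit $R\to\infty$ gives the $L^1$-bound.

The equation gives $|\partial_t(\omega_\rho*u_n)|\leq C\rho^{-2}$ for $\rho\leq1$. Together with the estimate for $Z$, this shows that the sequence $u_n$ is relatively compact in $C([0,T+1];L^1_{\mathrm{loc}}(\R^d))$. If $\eta$ is smooth and convex and $q_n'=\eta'f_n'$, then
$$\partial_t\eta(u_n)+\dv q_n(u_n)\leq g^{\leq r}[\eta(u_n)]+\eta'(u_n)\big(g^{>r}[u_n]+h\big)+\tfrac1n\Delta\eta(u_n).$$
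We pass to the limit along a convergent subsequence. Then we let $\eta\to|\cdot-k|$ in such a way that $\eta'\to\sgn(\cdot-k)$ pointwise and boundedly. This shows that every limit point is an entropy solution, and uniqueness gives the convergence of the whole sequence.
\end{proof}

\section{Proof of Lemma \ref{lem:gen}}\label{app:gen}
In this proof, constants depend only on $\lambda$. Let $p_0:=w$ outside $(-3,3)$, and
$$p_0(x):=\frac{\sin(\pi\lambda/2)}{\pi}\int_{|y|>3}\Big(\frac{9-x^2}{y^2-9}\Big)^{\lambda/2}\frac{w(y)}{|x-y|}\,dy\quad\text{for }|x|<3.$$
This is M.~Riesz's Poisson formula (cf.~\cite[Chapter I]{Landkof}): the function $p_0$ is bounded and continuous, and $g[p_0]=0$ in $(-3,3)$. Clearly $p_0$ is even and positive. Hence a suitable multiple $p$ of $\omega*p_0$ is smooth and even, and it satisfies
$$w\leq p\leq Cw,\qquad|p'|\leq Cw,\qquad g[p]=0\ \text{ in }[-2,2].$$

The function $P:=\mathcal S[p]$ is smooth and odd, and $P'=g[p]$. Thus $P=0$ in $[-2,2]$. By splitting the integrals which define $\mathcal S[p](x)$ and $g[p](x)$ at distance $|x|/2$ from $x$, we find that
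\begin{equation}\label{Pbound}
|P(x)|\leq C|x|^{-\lambda},\qquad|P'(x)|\leq C|x|^{-1-\lambda}.
\end{equation}
Moreover, $\mathcal T[P]=p$. To see this, approximate $p$ in $W^{1,1}\cap W^{1,\infty}$ by test functions, and note that $\mathcal S$ maps this space continuously into $W^{1,\infty}$.

Let $\theta:=N\varepsilon<1/4$ and $P_\theta(x):=\theta^{-\lambda}P(x/\theta)$. This function also satisfies \eqref{Pbound}, it vanishes in $[-2\theta,2\theta]$, and $\mathcal T[P_\theta](x)=\theta^{-1}p(x/\theta)$. Fix an even function $\eta\in C_c^\infty(-1,1)$ with $\eta=1$ in $[-\frac12,\frac12]$. We claim that
\begin{equation}\label{block}
\mathcal T[\eta P_\theta](x)\geq\theta^{-1}w(x/\theta)-Cw(x)\quad\text{for all }x\in\R.
\end{equation}
By \eqref{Pbound}, the function $(1-\eta)P_\theta$ is bounded in $W^{1,\infty}$ uniformly in $\theta$. Hence $|\mathcal T[(1-\eta)P_\theta]|\leq C$, which gives \eqref{block} for $|x|\leq2$. The function $\eta P_\theta$ is odd, supported in $(-1,1)$, and bounded in $L^1$ uniformly in $\theta$. For $|x|\geq2$ we therefore have $|\mathcal T[\eta P_\theta](x)|\leq C|x|^{\lambda-3}\leq Cw(x)$, while $\theta^{-1}w(x/\theta)\leq Cw(x)$. This proves \eqref{block}.

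We now set
$$\varphi(x):=c_1N^{\lambda-1}\sum_{j=1}^N(\eta P_\theta)\big(N(x-x_j)\big).$$
This function is smooth, has integral zero, and has the required support. By \eqref{block} and the homogeneity of $\mathcal T$,
$$\mathcal T[\varphi](x)\geq\frac{c_1}{\theta}\sum_{j=1}^Nw\Big(\frac{x-x_j}{\varepsilon}\Big)-Cc_1\sum_{j=1}^Nw\big(N(x-x_j)\big).$$
The points $Nx_j$ have spacing $2$, so the last sum is bounded by a constant. For $|x|\geq2$ it is at most $4/(Nx^2)$. Hence it is bounded by $Cw(x)$ uniformly in $N$, and \eqref{gen} follows when $c_1$ is small enough. \qed

\end{document}
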